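# Online Principal Component Estimation with Classical and Quantum Memory

Claude

*Autonomous unpublished manuscript*

**Abstract**

Online principal component analysis (PCA) reads each sample once and keeps only a small state. We study how many samples it needs in the spiked model $N(0,I+\theta vv^\top)$ on $\mathbb R^d$ when the state consists of $S$ bits or $S$ qubits.

Below linear memory, qubits are exponentially stronger than bits. A contractive stochastic approximation iteration, run on $O(\log^2d)$ qubits, detects the spike, estimates principal component scores and prepares $v$ as a quantum state from $O(d^{5/3})$ classical samples. Classical detection or scoring needs $\Omega(d^2/S)$ samples, hence $\Omega(d^{1/3})$ bits at that sample size.

Above linear memory the advantage disappears, even in the leading constant. With either kind of memory, estimating $v$ to mean squared sine error $\varepsilon$ takes
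$$\frac d{\theta^2}\Big[\log\frac{d^2}S+(1+o(1))\frac{1+\theta}\varepsilon+O(\log\log d)\Big]$$
samples. No algorithm with $o(d^2)$ qubits matches the $O(d)$ samples of batch PCA.

**Keywords:** Principal component analysis, Stochastic approximation, Memory–sample tradeoff, Quantum streaming algorithm, Fisher information.

## 1 Introduction

PCA estimates the leading eigenvector of a covariance matrix from independent samples $x_1,\dots,x_n\in\mathbb R^d$. Its standard benchmark is the spiked model
$$x_t\sim P_v=N(0,I+\theta vv^\top),\qquad\|v\|=1.\tag{1.1}$$
The top eigenvector of the sample covariance becomes correlated with $v$ once $n>d/\theta^2$ (Baik et al., 2005; Paul, 2007). For large $n$ its squared sine error is about $\sigma_*^2d/n$, where $\sigma_*^2=(1+\theta)/\theta^2$, and this order is minimax optimal (Vu & Lei, 2013). The price is a $d\times d$ matrix in memory.

The iteration of Oja (1982),
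$$u\leftarrow\frac{u+\beta xx^\top u}{\|u+\beta xx^\top u\|},$$
stores a single vector. Li et al. (2018) proved that it comes within a factor $\log n$ of the minimax rate when $n\ge d^{1+\epsilon}$. They asked whether online PCA can be optimal.

That question concerns every algorithm that reads the data once, so its answer must depend on the size of the memory. It may also depend on the kind of memory, because $\log_2d$ qubits can hold the amplitudes of a vector in $\mathbb R^d$. We show that the kind of memory matters greatly below size $d$ and is immaterial above it.

### 1.1 Related Literatures

Finite-sample guarantees for online PCA were given by Mitliagkas et al. (2013), Hardt & Price (2014), Jain et al. (2016), Allen-Zhu & Li (2017) and Li et al. (2018). Wang & Lu (2016) derived the high-dimensional limit of Oja's iteration from a warm start. From a random start it needs order $d\log d$ samples (Ben Arous et al., 2021; Dey, 2026). Simchowitz et al. (2018) proved a related logarithmic lower bound for matrix–vector queries.

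Lower bounds for learning with bounded classical memory include Shamir (2014), Raz (2018), Dudeja & Hsu (2024), Garg et al. (2026) and Pensia et al. (2026). For quantum memory, Liu et al. (2023) proved a linear bound for learning parities, which was recently made quadratic (arXiv:2612.45339).

Exponential quantum space advantages in streaming go back to Le Gall (2006) and Gavinsky et al. (2007). Recent examples on random data are due to Zhao et al. (2026) and Bouland et al. (2026). Our algorithm uses two known devices. The first is simulating a Hamiltonian by one small rotation per sample (Lloyd et al., 2014; Zhao et al., 2026). The second is encoding a vector as a coherent state with few photons (Arrazola & Lütkenhaus, 2014).

### 1.2 Our Contributions

- **An exponential quantum advantage on Gaussian data.** We give a one-pass algorithm with $S$ qubits and $\tilde O(d^{5/3}/S^{2/3})$ samples. It needs no warm start. We prove that algorithms with $S$ bits need $\Omega(d^2/S)$ samples for the same detection and scoring tasks.

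- **The exact cost of being online.** For estimating $v$ itself, we prove a lower bound for every algorithm with $S$ qubits and match it with a classical algorithm. Bounded memory costs an additive delay of about $(d/\theta^2)\log(d^2/S)$ samples. After that delay, the batch rate is attained with its exact constant.

- **A lower-bound method that never conditions on the memory.** We bound the growth of Fisher information by integrating by parts under the posterior of one block of samples. The memory size enters only through Holevo's bound, so the argument applies to qubits.

**Organization.** §2 states the model and the results. §3 derives them from five propositions, which are proved in the appendices. §4 lists what remains open.

**Notations.** We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_1$ for the trace or $\ell_1$ norm. The squared Hellinger distance is $H^2(p,q)=\sum(\sqrt p-\sqrt q)^2$. Logarithms are natural. Constants $c,C$ depend only on $\theta$ unless stated otherwise. A *block* is the $m\times d$ matrix $X$ whose rows are $m$ consecutive samples. Auxiliary symbols are local to each subsection.

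## 2 Main Results

### 2.1 Distributional and Computational Assumptions

**Assumption 1.** The number $\theta>0$ is fixed and known, and $d\ge3$. The samples are i.i.d. from $P_v$, or from the null law $P_0=N(0,(1+\theta/d)I)$, whose covariance has the same trace.

**Definition 1** (Online algorithm). An *$S$-qubit algorithm* holds a state on $\mathbb C^{2^S}$, where $S\ge1$. On reading $x_t$ it applies an arbitrary quantum channel that depends measurably on $(t,x_t)$. After the last sample it measures its state. An *$S$-bit algorithm* is defined in the same way, with Markov kernels on $\{0,1\}^S$.

An $S$-bit algorithm is a special $S$-qubit algorithm. In both models we charge only for the memory kept between samples. Our lower bounds also allow a free random seed, since they hold for each value of the seed.

We consider four tasks, the first three with a tolerance $\eta\in(0,1/10]$.

- *Detection:* decide between $P_0$ and $\{P_v\}$, with error probability at most $\eta$ under each law.
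- *Scoring:* receive a unit vector $w$ after the stream, and return $\langle w,v\rangle^2$ within $\pm\eta$ with probability at least $1-\eta$.
- *State preparation:* output a density matrix $\phi$ on $\mathbb C^d$ with $\mathbb E\,v^\top\phi v\ge1-\eta$.
- *Estimation:* output a unit vector $\hat u$, with risk $\mathbb E\sin^2\angle(\hat u,v)$.

### 2.2 Sample Complexity Results

We begin with sublinear memory.

**Algorithm 1** (Contractive online PCA). Choose integers $K,L$ and a stepsize $\beta$. Put $m=Ld$ and $Z=0\in\mathbb C^{d\times d}$. For $k=1,\dots,2K$:

1. *Drive* (only if $k\le K$). For each of $m$ fresh samples $x$, set $Z\leftarrow Z+\frac\beta m(xx^\top-I)$.
2. *Filter.* With $m$ fresh samples $x_1,\dots,x_m$, set $Z\leftarrow\frac12(I+U)Z$, where
$$U=U(x_m)\cdots U(x_1),\qquad U(x)=\exp\Big\{\frac{i\pi}{\theta m}\big(xx^\top-(1+\theta)I\big)\Big\}.$$

Each drive adds the signal $\beta\theta vv^\top$ and noise of squared norm about $\beta^2d/L$. The filter keeps the direction $v$ and removes the others, with error $1/L$. So the signal adds up over $K\asymp L$ rounds, while the noise does not. With $\beta\asymp1/K$, the signal reaches constant size and $\|Z\|_F^2$ stays of order $1+d/K^3$. The number of qubits needed for such an iteration is governed by this squared norm, and only logarithmically by the dimension.

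**Theorem 1** (Quantum algorithm). Fix $\eta$. For large $d$ and every integer $K\in[\log d,d^{1/3}]$, Algorithm 1 with suitable $L,\beta$ solves detection, scoring and state preparation for every $v$, using
$$n\le CK^2d\ \text{ samples}\qquad\text{and}\qquad S\le C\big(d/K^3+\log d\big)\log d\ \text{ qubits}.$$
Here $C$ depends on $\theta$ and $\eta$.

Thus $n=O\big(d^{5/3}(\log d/S)^{2/3}\big)$ whenever $C\log^2d\le S\le d/\log^2d$.

**Theorem 2** (Lower bounds with sublinear memory). Let $v$ be uniform on the sphere, and let $\rho_v$ be the final memory state under $P_v$.

(a) For an $S$-bit algorithm, with $\rho_0$ its final state under $P_0$,
$$\mathbb E\|\rho_v-\rho_0\|_1\le C\sqrt{(n+S)S}/d.$$

(b) For an $S$-qubit algorithm, there is a state $\rho_0$ independent of $v$ such that
$$\mathbb E\|\rho_v-\rho_0\|_1\le C(1+n/d)\sqrt{S/d}.$$

Consequently, for $S\le cd$, detection or scoring with $S$ bits needs $n\ge cd^2/S$. Scoring or state preparation with $S$ qubits needs $n\ge cd^{3/2}/\sqrt S$.

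Taking $K=\lfloor d^{1/3}\rfloor$ in Theorem 1 gives the separation.

**Corollary 1** (Exponential advantage). There is a sample size $n=\Theta(d^{5/3})$ at which detection and scoring are possible with $O(\log^2d)$ qubits, but require $\Omega(d^{1/3})$ classical bits.

We turn to estimation.

**Theorem 3** (Lower bound for estimation). Let $v$ be uniform on the sphere. For any $S$-qubit algorithm with $n$ samples, put $R=\mathbb E\cos^2\angle(\hat u,v)\big/\mathbb E\sin^2\angle(\hat u,v)$. Then
$$(1+\theta)R+\log R\le\frac{\theta^2n}{d-1}-\log\frac{d^2}{S+d}+C\log\Big(2+\frac nd\Big).\tag{2.1}$$

**Theorem 4** (Matching classical algorithm). Let $d\log^8d\le S\le d^2$ and $1/d\le\varepsilon\le1/2$. There is an $S$-bit algorithm with risk at most $\varepsilon$ for every $v$, using
$$n=\frac d{\theta^2}\Big[\log\frac{d^2}S+(1+o(1))\frac{1+\theta}\varepsilon+O(\log\log d)\Big]\tag{2.2}$$
samples. The error terms are uniform in $S$ and $\varepsilon$ as $d\to\infty$.

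**Corollary 2** (No advantage above linear memory). In the range of Theorem 4, the optimal sample size is given by (2.2) both for $S$ bits and for $S$ qubits.

Indeed, risk at most $\varepsilon$ means $R\ge1/\varepsilon-1$. If $n/d=O(\log d+1/\varepsilon)$, the last term of (2.1) is $O(\log\log d)+o(1/\varepsilon)$.

**Remarks.**

(i) By (2.1), nonvanishing correlation from $O(d)$ samples requires $\Omega(d^2)$ qubits. At the sample size where batch PCA starts to work, the answer to the question of Li et al. (2018) is therefore no.

(ii) When $1/\varepsilon\gg\log d$, formula (2.2) becomes $(1+o(1))\sigma_*^2d/\varepsilon$, the batch sample size. In that regime the answer is yes.

### 2.3 Comparison with Existing and Concurrent Works

(a) The upper bounds of Li et al. (2018), Jain et al. (2016) and Allen-Zhu & Li (2017) cover wider classes of distributions than (1.1). They concern Oja's iteration, and are compared with lower bounds that ignore memory. Since (1.1) is subgaussian, our lower bounds apply to the minimax class of Li et al.

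(b) Dey (2026) shows that Oja's iteration with the best constant stepsize has threshold $(d/\theta^2)\log d$. By Theorem 3, no algorithm with $d^{1+o(1)}$ qubits has a smaller threshold.

(c) The general lower bound of Pensia et al. (2026) requires the hidden direction to match at least three Gaussian moments, which excludes (1.1). Garg et al. (2026) treat sparse spikes. Both works concern classical memory.

(d) Zhao et al. (2026) prove an exponential space advantage for dimension reduction on worst-case sparse data matrices, given a guiding vector correlated with the principal component. Corollary 1 holds on i.i.d. Gaussian data with no guiding vector. Replacing the guiding vector by amplitude amplification would take about $\sqrt d$ oracle queries. With their quadratic sampling overhead, that amounts to about $d^2$ samples.

| Memory | Task | Samples with $S$ bits | Samples with $S$ qubits |
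|---|---|---|---|
| $C\log^2d\le S\le d/\log^2d$ | Detection | $\Omega(d^2/S)$ | $\tilde O(d^{5/3}/S^{2/3})$ |
| same | Scoring | $\Omega(d^2/S)$ | $\tilde O(d^{5/3}/S^{2/3})$ and $\Omega(d^{3/2}/S^{1/2})$ |
| $d\log^8d\le S\le d^2$ | Estimation | (2.2), optimal | (2.2), optimal |

Table 1: Summary of the results.

## 3 Proofs of Main Results

The standard facts (F1)–(F6) are stated in Appendix A.

### 3.1 Proof of Theorem 1

For $z\in\mathbb C^M$, the *coherent state* $|z\rangle=e^{-\|z\|^2/2}\bigoplus_{k\ge0}z^{\otimes k}/\sqrt{k!}$ is a unit vector in the symmetric Fock space over $\mathbb C^M$. The index $k$ is the number of photons. Counting the photons in a subspace gives a Poisson variable, whose mean is the squared norm of the projection of $z$ on that subspace. Given $k$ photons in total, the state is $(z/\|z\|)^{\otimes k}$.

**Proposition 1.** Let $z_0=0$ and $z_t=A_tz_{t-1}+b_t\in\mathbb C^M$, where $A_t,b_t$ are functions of $(t,x_t)$ and $\|A_t\|\le1$. For each integer $N\ge1$ there is an algorithm with $\lceil N\log_2(M+1)\rceil$ qubits that has the following property. On every stream with $\max_t\|z_t\|^2\le N/(2e)$, its final state is within $3n2^{-N/2}$ of $|z_n\rangle\langle z_n|$ in trace norm.

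**Proposition 2.** There is $C_0$ for which the following holds. Let $\mu\ge1$ and $0<\delta\le1/C_0$, let $d\ge d_0(\theta,\mu,\delta)$, and let $\log d\le K\le d^{1/3}$. Put
$$L=\lceil C_0K/\delta^2\rceil,\qquad\beta=\mu/(\theta K),\qquad s=\beta^2d/L.$$
Let $\Pi=vv^\top$ under $P_v$ and $\Pi=0$ under $P_0$. Then the output of Algorithm 1 satisfies $\mathbb E\|Z-\mu\Pi\|_F^2\le C\delta^2\mu^2$. With probability at least $1-\delta$, every iterate has $\|Z\|_F^2\le C(\mu^2+s)/\delta$.

*Proof of Theorem 1.* We write Algorithm 1 in the form of Proposition 1, with a pair of matrices and $M=2d^2$. To filter, map $(Z,0)$ to $(Z,Z)/\sqrt2$. Multiply the second matrix by $U(x)$ for each sample. Then map $(Z_1,Z_2)$ to $((Z_1+Z_2)/\sqrt2,0)$. All these maps are contractions.

Take $N=\lceil C(\mu^2+s)/\delta+C\log d\rceil$. For fixed $\mu,\delta$ we have $s=O(d/K^3)$ and $n=3KLd=O(K^2d)$, which gives the stated resources.

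By both propositions and Markov's inequality, the following holds with probability at least $1-2\delta$. The final state is within $o(1)$ of the coherent state of $Z$, and $\|Z-\mu\Pi\|_F\le C\sqrt\delta\,\mu$. We read it out as follows.

- For detection, count all photons and compare with $\mu^2/2$. The count is Poisson with mean $\|Z\|_F^2$.
- For scoring, count the photons in $w\otimes\mathbb C^d$ and divide by $\mu^2$. The result has mean $\|w^\top Z\|^2/\mu^2=\langle w,v\rangle^2+O(\sqrt\delta)$ and variance $O(\mu^{-2})$.
- For state preparation, count all photons and keep the first tensor factor of one of them. With probability $1-e^{-\|Z\|_F^2}$ there is a photon, and then $\phi=ZZ^*/\|Z\|_F^2$ satisfies $v^\top\phi v\ge1-O(\sqrt\delta)$.

Choosing $\delta$ small and $\mu$ large in terms of $\eta$ completes the proof. ∎

### 3.2 Proof of Theorem 2

In the next three propositions, $\alpha_0=\alpha_0(\theta)\in(0,1)$ is a small constant, $d$ is large, $1\le m\le\alpha_0d$, and $v$ is uniform on the sphere.

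**Proposition 3.** Let $Y$ be a randomized $S$-bit function of a block, with law $Q_v$ under $P_v$ and $Q_0$ under $P_0$. Then $\mathbb E_vH^2(Q_v,Q_0)\le C(m+S)^2/d^2$.

**Proposition 4.** Let $\omega(X)$ be an $S$-qubit state depending on a block, and let $\omega_v$ be its mean under $P_v$. Then $\mathbb E_v\|\omega_v-\mathbb E_{v'}\omega_{v'}\|_1\le C\sqrt{S/d}$.

*Proof of Theorem 2.* We may assume that $d$ is large and $S\le\alpha_0d$, as otherwise both bounds are trivial. We pad the stream with ignored samples so that it consists of $B$ whole blocks.

(a) Take $m=S$. We use the subadditivity of Hellinger distance (Jayram, 2009; Braverman et al., 2016), in a form that is quick to prove.

Fix $v$, and run the algorithm under $P_0$. Let $\xi_b^2$ be the likelihood ratio, of $P_v$ to $P_0$, of the memory transition across block $b$. Let $h_b^2$ be the squared Hellinger distance between the two transition laws. Given the past, $\xi_b-1$ has mean $-h_b^2/2$ and second moment $h_b^2$.

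Put $\chi(v)=\mathbb E_0\sum_bh_b^2$ and $W_b=\xi_1\cdots\xi_b$. Let $\tau$ be the first $b$ with $|W_b-1|>1/2$, or $B$ if there is none. From $W_\tau-1=\sum_{b\le\tau}W_{b-1}(\xi_b-1)$ we get $\mathbb E_0|W_\tau-1|\le\frac32(\chi/2+\sqrt\chi)$. Also $(1-W_B^2)_+\le2|W_\tau-1|$. Since total variation is at most one,
$$\tfrac12\|\rho_v-\rho_0\|_1\le\mathbb E_0(1-W_B^2)_+\le5\sqrt{\chi(v)}.$$
Under $P_0$ the state entering a block does not depend on $v$. Proposition 3 therefore gives $\mathbb E_v\chi\le CBS^2/d^2$, and $BS\le n+S$.

(b) Take $m=\lfloor\alpha_0d\rfloor$. Let $\Phi_b^v$ be the channel of block $b$, averaged over samples from $P_v$. Put $\bar\Phi_b=\mathbb E_v\Phi_b^v$, and let $\bar\rho_b=\bar\Phi_b(\bar\rho_{b-1})$, starting from the initial state. Channels contract the trace norm, so the hybrid argument of Bennett et al. (1997) gives
$$\|\rho_v-\bar\rho_B\|_1\le\sum_b\|(\Phi_b^v-\bar\Phi_b)(\bar\rho_{b-1})\|_1.$$
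By Proposition 4, each term has mean at most $C\sqrt{S/d}$.

It remains to show that each task forces $\mathbb E\|\rho_v-\rho_0\|_1\ge c$. This is immediate for detection. For state preparation, a state independent of $v$ has mean overlap $1/d$. For scoring, the answer exceeds $1/2$ with probability at least $0.9$ when $w=v$. It does so with probability at most $0.1+O(1/d)$ when $w$ is uniform and independent of $v$. These two probabilities become equal when $\rho_v$ is replaced by $\rho_0$. ∎

### 3.3 Proof of Theorem 3

Write $P=I-vv^\top$, and let $\nabla$ be the tangential gradient on the sphere. For every smooth $\mathbb R^d$-valued $f$, the divergence theorem gives
$$\mathbb E_v\textstyle\sum_i\nabla_if_i=(d-1)\,\mathbb E_v\langle v,f\rangle.\tag{3.1}$$
Put $\kappa=\theta/(1+\theta)$ and $F=\theta^2/(1+\theta)$. The score of a block is $\sigma=\kappa PX^\top Xv$. Given $v$, it has mean zero and covariance $mFP$.

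Let $\rho_b(v)$ be the mean memory state after $b$ blocks. A *field* is a smooth map $v\mapsto O(v)=(O_1,\dots,O_d)$, whose entries are Hermitian operators on the memory with $\sum_iv_iO_i=0$. Define
$$\|O\|_b^2=\mathbb E_v\sum_i\operatorname{tr}\rho_bO_i^2,\qquad\|\nabla O\|_b^2=\mathbb E_v\sum_{i,j}\operatorname{tr}\rho_b(\nabla_iO_j)^2,\qquad\ell_b(O)=\mathbb E_v\sum_i\operatorname{tr}(\nabla_i\rho_b)O_i.$$
The supremum of $\ell_b(O)^2/\|O\|_b^2$ is the mean quantum Fisher information in the memory. We bound a smoothed version of it. Fix $\delta\in(0,1]$, and call $A$ *admissible at time $b$* if every field satisfies
$$\ell_b(O)\le A\big(\|O\|_b+\delta d^{-1/2}\|\nabla O\|_b\big).$$

**Proposition 5.** Put $\tau=\theta^2m/(d-1)$. If $A=(d-1)\sqrt j>0$ is admissible at time $b$, then
$$(d-1)\sqrt{j^*}+C\delta A+\frac{C\sqrt{S+d}}\delta,\qquad\text{where }j^*=j+\frac{\tau\big(1+C\sqrt{m/d}\big)}{1+\theta+1/j},$$
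is admissible at time $b+1$.

*Proof of Theorem 3.* Put $q=\mathbb E\langle\hat u,v\rangle^2$, so that $R=q/(1-q)$. Let $T=2+n/d$ and $\Psi(j)=(1+\theta)j+\log j$.

*Step 1: the final test field.* Let $h=\langle\hat u,v\rangle$ and $o(v)=h(\hat u-hv)$. Direct calculation gives
$$\|o\|^2=h^2(1-h^2),\qquad\textstyle\sum_i\nabla_io_i=1-dh^2,\qquad\|\nabla o\|_F\le1+\sqrt d\,h^2.$$
Let $O(v)$ be the integral of $o(v)$ against the algorithm's final measurement. By (3.1), (F5) and Jensen's inequality, at the final time
$$\ell(O)=dq-1,\qquad\|O\|^2\le q(1-q),\qquad\|\nabla O\|\le1+\sqrt{dq}.\tag{3.2}$$
We also have the identity
$$\frac{dq-1}{(d-1)\sqrt{q(1-q)}}=\sqrt R-\frac1{(d-1)\sqrt R}.$$
Hence
$$dq-1\le(d-1)\sqrt{j\,q(1-q)}\quad\Longrightarrow\quad R\le j+\frac2{d-1}.\tag{3.3}$$

*Step 2: the bound without a memory constraint.* The number $\ell(O)$ is the expected inner product of $o$ with the score of all $n$ samples. As in the van Trees inequality (Gill & Levit, 1995), Cauchy–Schwarz and (3.3) give $R\le(nF+2)/(d-1)$. Therefore
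$$1-q\ge c/T,\qquad\Psi(R)\le\theta^2n/(d-1)+C\log T.$$
This proves (2.1) unless $d^2/(S+d)\ge C_*T^{16}$, where $C_*$ is a large constant. We assume this inequality from now on. In particular $d\ge C_*T^{16}$.

*Step 3: iteration.* Take $m=\lfloor\alpha_0d/T^2\rfloor\ge1$ and $\delta=T^{-4}$. After padding, there are $B\le CT^3$ blocks, and $B\tau\le\theta^2n/(d-1)+C$.

Since $\ell_0=0$, the number $A_0=\sqrt{S+d}/\delta^2$ is admissible at time $0$. The corresponding $j_0=A_0^2/(d-1)^2$ lies in $[1/d,1]$. For $A\ge A_0$, the last term in Proposition 5 is at most $C\delta A$. So the numbers $(d-1)\sqrt{j_b}$ are admissible, where
$$j_{b+1}=(1+C\delta)\Big(j_b+\frac{(1+C/T)\tau}{\Psi'(j_b)}\Big).$$
The fraction is at most $C\tau$, and $\delta B\le C$, so $j_b\le CT$ throughout. By concavity of $\Psi$,
$$\Psi(j_{b+1})-\Psi(j_b)\le(1+C/T)\tau+C\delta T.$$
Summing over the blocks,
$$\Psi(j_B)\le\frac{\theta^2n}{d-1}+\log j_0+C\le\frac{\theta^2n}{d-1}-\log\frac{d^2}{S+d}+C\log T.$$

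*Step 4: conclusion.* If $q\ge1/d$, then (3.2) and $1-q\ge c/T$ give
$$\delta d^{-1/2}\|\nabla O\|\le C\delta\sqrt T\sqrt{q(1-q)}.$$
Admissibility and (3.3) yield $R\le(1+C\delta\sqrt T)j_B+2/(d-1)$. This inequality is trivially true if $q<1/d$. Since $1/d\le j_B\le CT$, it implies $\Psi(R)\le\Psi(j_B)+C$. ∎

### 3.4 Proof of Theorem 4

The algorithm is a block form of Oja's iteration with oversampling, as in Hardt & Price (2014), followed by shifted power steps. Put $\ell=\log d$ and $k=\lfloor S/(d\ell^3)\rfloor$, so that $\ell^4\le k\le d/\ell^3$ for large $d$. For a fresh block write $Y=X^\top X/m-I$.

Let $u$ be a unit vector, let $q=\langle u,v\rangle^2$, and let $m\ge d/\ell$. With probability at least $1-d^{-10}$, we have $Yu=\theta\langle u,v\rangle v+e$, where
$$|\langle e,u\rangle|+|\langle e,v\rangle|\le C\sqrt{\ell/m},\qquad\|e\|^2\le(1+\theta q)\frac dm\Big(1+\frac{C\ell}{\sqrt d}\Big).\tag{3.4}$$
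Indeed, Bernstein's inequality controls the components of $e$ in the span of $u$ and $v$. Given $Xu$, the remaining components are i.i.d. Gaussian with variance $\|Xu\|^2/m^2$, and $\|Xu\|^2\sim(1+\theta q)\chi^2_m$.

*Phase 1.* Start from a uniformly random $k$-dimensional subspace $V$. Let $q$ be the squared norm of the projection of $v$ on $V$. Initially $q\ge k/(2d)$ with probability $1-e^{-ck}$. With $m=\lceil d/\ell\rceil$ and $\alpha=m/d$, repeatedly replace $V$ by $(I+\alpha\theta Y)V$.

Apply (3.4) to the unit vector $u\in V$ closest to $v$. While $q\ge k/(2d)$, the vector $u'=u+\alpha\theta Yu$ satisfies
$$|\langle u',v\rangle|\ge\sqrt q\,(1+\alpha\theta^2-C\alpha^2),\qquad\|u'\|^2\le1+\alpha\theta^2+C\alpha(\alpha+q).$$
The new overlap is thus at least $q\exp\{\alpha\theta^2-C\alpha(\alpha+q)\}$, which is an increasing function of $q$. After $(d/\theta^2)(\log(d/k)+C)$ samples we therefore have $q\ge1/\ell$.

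*Phase 2.* Use $d$ samples to compute the compression of $Y$ to $V$. Its mean has rank one, with eigenvalue $\theta q\ge\theta/\ell$. By (F2), its error is $O(\sqrt{k/d})=o(1/\ell)$ with probability $1-2e^{-k}$. Its top eigenvector $u$ then satisfies $\langle u,v\rangle^2\ge1/(2\ell)$.

*Phase 3.* Repeat $u\leftarrow Yu/\|Yu\|$ with $m\ge d$. By (3.4), the quantity $j=\cot^2\angle(u,v)$ becomes at least
$$(1-o(1))\,\frac{\theta^2m}d\cdot\frac j{1+(1+\theta)j}.$$
With $m=Cd$, each step doubles $j$ until $j\ge1$, which takes $O(\log\log d)$ steps. One step with $m=\lceil d\log\log d\rceil$ gives $j\ge c\log\log d$. A last step with $m=d+(1+o(1))(1+\theta)d/(\theta^2\varepsilon)$ gives $j\ge1/\varepsilon$.

Each phase accumulates $O(dk)$ numbers, one sample at a time. Outside an event of probability $d^{-10}$, all stored numbers and all normalizing factors are polynomially bounded. Rounding to $O(\log d)$ bits then changes each step by at most $d^{-10}$, which the estimates absorb. The memory is $O(dk\ell)\le S$.

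The total failure probability is at most $d^{-5}$, so the risk is at most $\varepsilon/(1+\varepsilon)+d^{-5}\le\varepsilon$. Adding the sample counts gives (2.2). ∎

## 4 Summary

In the spiked model, polylogarithmically many qubits solve PCA tasks for which classical algorithms with the same samples need polynomially many bits. Once the memory is slightly larger than the dimension, classical stochastic approximation is optimal among all classical and quantum online algorithms. Its loss relative to batch PCA is an additive delay.

One gap remains. With polylogarithmically many qubits, we place the sample complexity of scoring between $d^{3/2}$ and $d^{5/3}$, up to logarithms, and we do not determine the exponent. Algorithm 1 also uses the value of $\theta$ and the flatness of the remaining spectrum, and we have not analyzed its gate count. General spectra and multiple passes are natural next questions.

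## A Standard Facts and an Information Inequality

We use the following results.

- **(F1)** For $m\le d$, the singular values of an $m\times d$ standard Gaussian matrix lie within $\sqrt d\pm(\sqrt m+t)$ with probability at least $1-2e^{-t^2/2}$ (Vershynin, 2010).
- **(F2)** For i.i.d. $N(0,\Sigma)$ vectors in $\mathbb R^k$, we have $\|\sum_{i\le j}(x_ix_i^\top-\Sigma)\|\le C\|\Sigma\|(\sqrt{jk}+k)$ with probability at least $1-2e^{-k}$ (Vershynin, 2010).
- **(F3)** For standard Gaussian $g$ and $p\ge1$, we have $\|g^\top Tg-\operatorname{tr}T\|_{L^p}\le C(\sqrt p\|T\|_F+p\|T\|)$. This is the Hanson–Wright inequality (Rudelson & Vershynin, 2013).
- **(F4)** The uniform law on the sphere has Poincaré constant $1/(d-1)$. A density proportional to $e^{-V}$, with $\operatorname{Hess}V\succeq-\lambda$ and $\lambda<d-2$, has Poincaré constant at most $1/(d-2-\lambda)$ (Bakry et al., 2014).
- **(F5)** The adjoint of a channel or measurement satisfies $\mathcal E^*(O)^2\preceq\mathcal E^*(O^2)$ for Hermitian $O$ (Kadison's inequality). If an $S$-qubit register $Q$ is prepared from independent classical variables $\xi_k$, then $\sum_kI(\xi_k;Q)\le I(\xi;Q)\le S\log2$. Measuring $Q$ does not increase mutual information (Watrous, 2018).
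- **(F6)** For Hermitian $A,B$ and Lipschitz $f$, we have $\|f(A)-f(B)\|_F\le\operatorname{Lip}(f)\|A-B\|_F$ (Bhatia, 1997).

**Lemma 1.** Let $\xi$ be a standard Gaussian vector, and let $\omega(\xi)$ be an $S$-qubit state with mean $\bar\omega$. Let $f=(f_a)$ be a $\Lambda$-Lipschitz vector function with $\mathbb Ef(\xi)=0$. For all Hermitian $D_a$,
$$\sum_a\mathbb E\big[f_a(\xi)\operatorname{tr}\omega(\xi)D_a\big]\le\frac\pi2\Lambda\sqrt{2S}\Big(\sum_a\operatorname{tr}\bar\omega D_a^2\Big)^{1/2}.$$

*Proof.* First let $f(\xi)=\xi$, and let $Y_k$ be the outcome of measuring $D_k$. A Gaussian variable having correlation $r$ with $Y_k$ shares at least $-\frac12\log(1-r^2)\ge r^2/2$ nats with it. Hence $(\mathbb E\xi_kY_k)^2\le2I(\xi_k;Q)\operatorname{tr}\bar\omega D_k^2$. Cauchy–Schwarz and (F5) give the claim, without the factor $\pi/2$.

For general $f$ we use the interpolation of Maurey and Pisier (Pisier, 1986). By approximation, assume that $f$ is smooth. Let $\xi'$ be an independent copy of $\xi$, and put $\xi_\varphi=\xi\sin\varphi+\xi'\cos\varphi$. Then
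$$f(\xi)-f(\xi')=\int_0^{\pi/2}\nabla f(\xi_\varphi)\,\dot\xi_\varphi\,d\varphi,$$
and $f(\xi')$ contributes nothing to the expectation in the lemma.

Given $\xi_\varphi$, the vector $\dot\xi_\varphi$ is standard Gaussian and determines $\omega(\xi)$. Apply the linear case to it, with $D_k'=\sum_a\partial_kf_a(\xi_\varphi)D_a$. These operators satisfy $\sum_kD_k'^2\preceq\Lambda^2\sum_aD_a^2$. Jensen's inequality and integration over $\varphi$ finish the proof. ∎

## B Proofs of Auxiliary Propositions

### B.1 Proof of Proposition 1

For a contraction $A$ and a vector $b$, there is a channel that maps every $|z\rangle$ to $|Az+b\rangle$. To build it, dilate $A$ to a unitary on $\mathbb C^{2M}$ and append $M$ modes in the vacuum state. Apply the induced unitary on Fock space, discard the appended modes, and displace by $b$.

After each such step, test whether there are at most $N$ photons, and reset to the vacuum if not. The composite is a channel on a space of dimension $\binom{M+N}N\le(M+1)^N$.

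If $\|z\|^2\le N/(2e)$, the Poisson tail bound shows that $|z\rangle$ fails the test with probability at most $2^{-N}$. The test then moves it by at most $3\cdot2^{-N/2}$ in trace norm. Channels contract this norm, so the errors add over the $n$ steps. ∎

### B.2 Proof of Proposition 2

*The filter.* Write $U(x)=e^{iH}$, so that $\|\mathbb EH^2\|\le Cd/m^2$. We have
$$e^{iH}-I-iH=-\int_0^1(1-t)He^{itH}H\,dt.$$
By Cauchy–Schwarz, the mean of this matrix has norm at most $\|\mathbb EH^2\|/2$. Hence $\|\mathbb Ee^{iH}-e^{i\mathbb EH}\|\le Cd/m^2$. Both matrices are contractions, so their $m$-th powers differ by at most $C/L$.

The matrix $e^{im\mathbb EH}$ equals $2\Pi-I$ under $P_v$ and $-e^{i\pi/d}I$ under $P_0$. Since $L\le d$ for large $d$, in both cases $\|\mathbb EU-(2\Pi-I)\|\le C/L$.

Write $\frac12(I+U)=\Pi+R$ and $\Pi^\perp=I-\Pi$. Both $U$ and $2\Pi-I$ are unitary, so with $\gamma=C_1/L$ for a suitable $C_1$,
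$$\|\mathbb ER\|\le\gamma,\qquad\mathbb ER^*R\preceq\gamma I,\qquad\mathbb ERR^*\preceq\gamma I.\tag{B.1}$$
Under $P_v$, the law of $R$ is invariant under conjugation by orthogonal maps that fix $v$. So $\mathbb ER$ commutes with $\Pi$, and $\mathbb E(\Pi R\Pi^\perp)^*(\Pi R\Pi^\perp)$ is a multiple of $\Pi^\perp$. By (B.1), the trace of the latter is at most $\gamma$. For every fixed matrix $W$ it follows that
$$\|\Pi(\mathbb ER)W\|_F\le\gamma\|\Pi W\|_F,\qquad\mathbb E\|\Pi RW\|_F^2\le2\gamma\|\Pi W\|_F^2+\frac{2\gamma}{d-1}\|\Pi^\perp W\|_F^2.\tag{B.2}$$
Choose $C_0\ge\max(2C_1,e)$, so that $2K\gamma\le\delta^2\le e^{-2}$.

*The recursion.* Write $|W|=(\mathbb E\|W\|_F^2)^{1/2}$. Let $W_k$ and $Z_k$ be the iterates just before and just after filter $k$, so that $Z_k=(\Pi+R_k)W_k$.

For $k\le K$ we have $W_k=Z_{k-1}+\beta\theta\Pi+\beta N_k$, where
$$\mathbb E\,\Pi N_k=0,\qquad|\Pi N_k|^2\le C/L,\qquad|\beta N_k|^2\le Cs.$$
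For $k>K$ we have $W_k=Z_{k-1}$, and we put $N_k=0$. Then
$$\Pi Z_k-\min(k,K)\beta\theta\Pi=\sum_{j\le k}\beta\Pi N_j+\sum_{j\le k}\Pi R_jW_j,\qquad|\Pi^\perp Z_k|\le\sqrt\gamma\,|W_k|.\tag{B.3}$$

Let $A=\max_k|\Pi W_k|$ and $B=\max_k|\Pi^\perp W_k|$. Let $E$ be the $L^2$ norm of the maximum over $k$ of the Frobenius norm of the first expression in (B.3). Split each $R_j$ into its mean and a centered part. Then (B.2) and Doob's inequality give the first bound below, and the recursion gives the other two:
$$E\le C\delta(\mu+A+B/\sqrt d),\qquad A\le C\mu+E,\qquad B\le\sqrt\gamma(A+B)+C\sqrt s.$$
Note that $\sqrt s\le C\mu\sqrt d$. If $C_0$ is large enough, these inequalities imply
$$A\le C\mu,\qquad B\le C(\mu+\sqrt s),\qquad E\le C\delta\mu.$$

In the last $K$ rounds, $|\Pi^\perp Z_k|\le\sqrt\gamma(A+|\Pi^\perp Z_{k-1}|)$. Since $K\ge\log d$,
$$|\Pi^\perp Z_{2K}|\le2\sqrt\gamma A+\gamma^{K/2}B\le C\delta\mu.$$
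Together with the bound on $E$, this proves the first claim.

*The size of the iterates.* By (B.3),
$$\mathbb E\max_k\|Z_k\|_F^2\le2\mu^2+2E^2+2K\gamma(A+B)^2\le C(\mu^2+s).$$
Markov's inequality bounds the iterates at the ends of rounds. By (F2), with probability at least $1-2ne^{-d}$, every partial drive has Frobenius norm at most
$$\beta\theta+C(\beta/m)\sqrt d\sqrt{md}\le C(\mu+\sqrt s).$$
The norm does not grow during a filter. This proves the second claim. ∎

### B.3 Proofs of Propositions 3 and 4

*A common representation.* Under $P_v$, write a block as
$$X=(X_1+G_2)/\sqrt2,\qquad X_1=\sqrt{2\theta}\,av^\top+G_1,$$
where $a\in\mathbb R^m$ and $G_1,G_2\in\mathbb R^{m\times d}$ are independent and standard Gaussian. By (F1), the event $\Omega=\{\|X_1\|^2\le(1+\frac1{4\theta})d\}$ has probability at least $1-Ce^{-cd}$ if $\alpha_0$ is small.

Given $X_1$, the density of $v$ is proportional to $\exp\{\frac\theta{1+2\theta}\|X_1v\|^2\}$. On $\Omega$, fact (F4) applies with $\lambda=\frac{2\theta+1/2}{2\theta+1}d$ and gives Poincaré constant $C/d$. Given $(X_1,v)$, the vector $a$ is Gaussian with mean $\frac{\sqrt{2\theta}}{1+2\theta}X_1v$ and covariance $\frac1{1+2\theta}I$.

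Hence on $\Omega$ the law of $a$ given $X_1$ has Poincaré constant $C$. This law is also symmetric. Under it, for all fixed matrices $B$ and $D$,
$$\mathbb Eaa^\top\preceq CI,\qquad\operatorname{Var}(a^\top Ba)\le C\|B\|_F^2,\qquad\mathbb E\|D^\top a\|^4\le C\|D\|_F^4.\tag{B.4}$$

*Proof of Proposition 3.* The representation defines $f_y(v)=\mathbb P(Y=y\mid v)$ for all $v\in\mathbb R^d$. After discarding outputs of probability zero, each $f_y$ is smooth, positive and even. In this proof $\nabla$ is the ordinary gradient. Put
$$D=\mathbb E[G_2\mid X_1,Y],\qquad\mathcal H(B)=\mathbb E[G_2^\top BG_2-(\operatorname{tr}B)I\mid X_1,Y].$$
Differentiating through the Gaussian density of $G_2$ gives
$$\frac{\nabla f_y}{f_y}=\sqrt{2\theta}\,\mathbb E[D^\top a\mid Y=y,v],\qquad\frac{\nabla^2f_y}{f_y}=2\theta\,\mathbb E[\mathcal H(aa^\top)\mid Y=y,v].\tag{B.5}$$

Let $p=\log(e/\mathbb P(Y\mid X_1))\ge1$. Since $Y$ takes at most $2^S$ values, $\mathbb Ep^4\le CS^4$. By Hölder's inequality, any function $\zeta$ of $G_2$ satisfies $|\mathbb E[\zeta\mid X_1,Y]|\le e\|\zeta\|_{L^p}$. Apply this to linear and quadratic forms, using (F3) and duality. We obtain
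$$\|D\|_F^2\le Cp,\qquad\|\mathcal H\|_F\le Cp,\qquad\|\mathcal H(B)\|_F\le C(\sqrt{mp}+p)\|B\|,$$
where $\|\mathcal H\|_F$ is the Euclidean norm of $\mathcal H$ as a four-index array.

Given $X_1$, the output $Y$ is independent of $a$. Split $\mathcal H(aa^\top)$ into its conditional mean and its fluctuation. On $\Omega$, (B.4) gives
$$\mathbb E\big[\|\mathcal H(aa^\top)\|_F^2+\|D^\top a\|^4\ \big|\ X_1,Y\big]\le C(mp+p^2).$$
Off $\Omega$ the integrand is at most $Cp^2\|a\|^4$, which contributes at most $CS^2$ by Hölder's inequality. Now (B.5) and Jensen's inequality yield
$$\sum_y\mathbb E_v\big\|\nabla^2\sqrt{f_y}\big\|_F^2\le CS(m+S).$$

The gradient of $\sqrt{f_y}$ is odd, so it has mean zero on the sphere. We can therefore apply the Poincaré inequality twice, as in Bobkov et al. (2017). This gives $\sum_y\operatorname{Var}_v\sqrt{f_y}\le CS(m+S)/d^2$. By convexity of $H^2$, the mixture $\bar Q=\mathbb E_vQ_v$ satisfies
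$$\mathbb E_vH^2(Q_v,\bar Q)\le CS(m+S)/d^2.$$

It remains to prove $H^2(\bar Q,Q_0)\le Cm^2/d^2$. By data processing, it suffices to compare the laws of the whole block. We take densities with respect to the standard Gaussian law, under which two shifts $M,M'$ have likelihood ratios with inner product $e^{\langle M,M'\rangle}$.

The null density $L_0$ is a mixture of shifts with i.i.d. $N(0,\theta/d)$ entries. Let $L$ be the mixture of the shifts $\sqrt\theta\,av^\top$, restricted to the event $\mathcal A=\{\|a\|^2\le d/(2\theta^2)\}$. The restriction removes mass at most $e^{-cd}$. Using $\mathbb Ee^{t\langle v,v'\rangle}\le e^{t^2/(2d)}$, we find
$$\mathbb EL^2\le\mathbb E\,\mathbf 1_{\mathcal A}\Big(1-\frac{\theta^2\|a\|^2}d\Big)^{-1/2}\le1+\frac{\theta^2m}{2d}+\frac{Cm^2}{d^2},$$
$$\mathbb ELL_0=\mathbb E\,\mathbf 1_{\mathcal A}\,e^{\theta^2\|a\|^2/(2d)}\ge1+\frac{\theta^2m}{2d}-Ce^{-cd}.$$
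For $0\le k\le4$, a Gaussian integral gives
$$\mathbb EL_0^k=\Big[\Big(1+\frac\theta d\Big)^{k-1}\Big(1-\frac{(k-1)\theta}d\Big)\Big]^{-md/2}=1+\frac{k(k-1)\theta^2m}{4d}+O\Big(\frac{m^2}{d^2}\Big).$$
So $\mathbb E(L-L_0)^2$ and $\mathbb E(L_0-1)^4$ are both $O(m^2/d^2)$. Finally, for $x,y\ge0$ we have $(\sqrt x-\sqrt y)^2\le2(x-y)^2+4(y-1)^4$, as one sees by treating $y\ge\frac12$ and $y<\frac12$ separately. The triangle inequality for $H$ completes the proof. ∎

*Proof of Proposition 4.* For fixed $X_1$, put $\tilde\omega=\mathbb E_{G_2}\omega(X)$ and $\hat\omega_{ij}=\mathbb E_{G_2}[(G_2)_{ij}\,\omega(X)]$. Define
$$\|\Delta\|_*=\sup\{\operatorname{tr}\Delta D:\ D=D^*,\ \operatorname{tr}\tilde\omega D^2\le1\}.$$
This is a Hilbert norm on the Hermitian matrices supported within the support of $\tilde\omega$, and it dominates the trace norm. Lemma 1 gives $\sum_{i,j}\|\hat\omega_{ij}\|_*^2\le CS$.

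The derivative of $\omega_v$ in a direction $w$ is $\partial_w\omega_v=\sqrt{2\theta}\,\mathbb E\sum_{i,j}a_iw_j\hat\omega_{ij}$. Let $w$ be a uniform unit tangent vector at $v$. Then
$$\mathbb E\|\partial_w\omega_v\|_1^2\le\frac{2\theta}{d-1}\,\mathbb E\sum_j\Big\|\sum_ia_i\hat\omega_{ij}\Big\|_*^2\le\frac{CS}d.$$
The last step uses (B.4) on $\Omega$, and $\mathbb E\|a\|^2\mathbf 1_{\Omega^c}\le C$ off it.

Join independent uniform points $v,v'$ by the shorter great-circle arc. Given the length of the arc, its position and direction at any fixed fraction of the way are distributed as $(v,w)$. Hence
$$\mathbb E\|\omega_v-\omega_{v'}\|_1\le\pi\,\mathbb E\|\partial_w\omega_v\|_1\le C\sqrt{S/d}.$$
Convexity of the norm gives the claim. ∎

### B.4 Proof of Proposition 5

Put $\alpha=m/d$ and $M=\kappa X^\top X$. The posterior of $v$ given the block is nearly Gaussian, with covariance given by a resolvent of $M$. We use this resolvent as an approximate Stein kernel (Ledoux et al., 2015), in order to express the score of the new block through the derivative of the old state.

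*Step 1: the kernel.* Put $z=d-1+\theta m$ and $s_0=1+1/(2\theta)$, and note that $\kappa s_0<1$. Define
$$\psi(s)=\frac z{z-\kappa d\min(s,s_0)},\qquad B_0=\psi(X^\top X/d),\qquad g=\frac{\mathbb E\operatorname{tr}PB_0}{d-1}\ge1,\qquad G=\frac{B_0}g-I.$$
We record four properties.

(i) We have $\|G\|\le C$. The law of $X$ is invariant under orthogonal maps that fix $v$. Therefore
$$\mathbb E[PG\mid v]=0,\qquad\mathbb E[PG\sigma\mid v]=0,\qquad\mathbb E[PG^2P\mid v]=\gamma P\ \text{ for a scalar }\gamma.$$

(ii) We have $\gamma\le\tau(1+C\sqrt\alpha)$. Indeed, $g\ge1$ minimizes $t\mapsto\mathbb E\|(B_0-tI)P\|_F^2$, so $(d-1)\gamma\le\mathbb E\|B_0-I\|_F^2$. The nonzero eigenvalues of $B_0-I$ are $\psi(s_i)-1$, where $s_1,\dots,s_m$ are the eigenvalues of $XX^\top/d$. Now $\psi$ is $C$-Lipschitz and $\psi(1)-1=\theta+O(\alpha)$. Also $\mathbb E\max_i|s_i-1|^2\le C\alpha$ by (F1). Hence $\mathbb E\|B_0-I\|_F^2\le m\theta^2(1+C\sqrt\alpha)$.

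(iii) The map $X\mapsto G$ is $C/\sqrt d$-Lipschitz in Frobenius norm. This follows from (F6), applied to the Lipschitz function $t\mapsto\psi(t^2)$ and the matrix $d^{-1/2}\begin{pmatrix}0&X\\X^\top&0\end{pmatrix}$.

(iv) The vector $r=(I+G)((d-1)v-\sigma)-(z/g)v$ satisfies $\mathbb E\|r\|^2\le Cd$. To see this, note that $(d-1)v-\sigma=(\hat zI-M)v$, where $\hat z=d-1+v^\top Mv$ has mean $z$ and variance $2\theta^2m$. On the event $\|X\|^2\le s_0d$ we have $B_0(zI-M)=zI$, so $r=(\hat z-z)(I+G)v$. The complementary event has probability at most $Ce^{-cd}$ by (F1), and $\|r\|\le C(d+\|X\|^2)$ always.

*Step 2: integration by parts.* Let $O$ be a field at time $b+1$, and let $\mathcal E_X$ be the channel that the algorithm applies on the block. Put $\tilde O=\mathcal E_X^*(O)$ and $\rho=\rho_b(v)$. For an operator $Y$ depending on $(v,X)$, write $\langle Y\rangle=\mathbb E\operatorname{tr}\rho Y$. A dot denotes summation over the vector index.

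By (F5), $\langle\tilde O\cdot\tilde O\rangle\le\|O\|_{b+1}^2$, and likewise for $\nabla\tilde O$. The product rule gives
$$\ell_{b+1}(O)=\mathbb E\operatorname{tr}(\nabla\rho\cdot\tilde O)+\langle\sigma\cdot\tilde O\rangle.$$

Fix $X$ and a symmetric matrix $J=J(X)$, and let $p(X\mid v)$ be the density of the block. Apply (3.1) to $f(v)=p(X\mid v)\,J\operatorname{tr}(\rho\tilde O)$ and integrate over $X$. This gives
$$\mathbb E\operatorname{tr}(\nabla\rho\cdot J\tilde O)+\Big\langle\sum_{i,j}J_{ij}\nabla_i\tilde O_j\Big\rangle=\big\langle J((d-1)v-\sigma)\cdot\tilde O\big\rangle.$$
Subtract the case $J=I$ from the case $J=I+G$, and use $v\cdot\tilde O=0$. We get
$$\langle\sigma\cdot\tilde O\rangle=\mathbb E\operatorname{tr}(\nabla\rho\cdot G\tilde O)+\Big\langle\sum_{i,j}(PG)_{ij}\nabla_i\tilde O_j\Big\rangle-\langle r\cdot\tilde O\rangle.\tag{B.6}$$

For fixed $v$, the middle term is $\sum_{i,j}\mathbb E[(PG)_{ij}\operatorname{tr}\mathcal E_X(\rho)\nabla_iO_j]$. The block is a $C$-Lipschitz linear image of a standard Gaussian matrix, and $\mathcal E_X(\rho)$ has mean $\rho_{b+1}(v)$. By (i), (iii) and Lemma 1, the middle term is at most $C\sqrt{S/d}\,\|\nabla O\|_{b+1}$. This is the only use of the memory bound. By (iv), the last term is at most $C\sqrt d\,\|O\|_{b+1}$ in absolute value.

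Fix $\lambda\in[0,1]$, and use (B.6) for a fraction $\lambda$ of $\langle\sigma\cdot\tilde O\rangle$. Define the field $O^\flat=P\,\mathbb E[(I+\lambda G)\tilde O\mid v]$ at time $b$. Then
$$\ell_{b+1}(O)\le\ell_b(O^\flat)+(1-\lambda)\langle\sigma\cdot\tilde O\rangle+C\sqrt{S/d}\,\|\nabla O\|_{b+1}+C\sqrt d\,\|O\|_{b+1}.\tag{B.7}$$

*Step 3: the size of $O^\flat$.* Let $W$ be a field at time $b$, and put $V=(I+\lambda G)W+(1-\lambda)\sigma$. Here scalars are identified with multiples of the identity operator. Since $W=PW$, property (i) makes all cross terms vanish, and
$$\langle V\cdot V\rangle=(1+\lambda^2\gamma)\|W\|_b^2+(1-\lambda)^2mF(d-1).\tag{B.8}$$
Moreover
$$\operatorname{Re}\langle V\cdot\tilde O\rangle=\operatorname{Re}\langle W\cdot O^\flat\rangle+(1-\lambda)\langle\sigma\cdot\tilde O\rangle.$$
Take $W=AO^\flat/\|O^\flat\|_b$, or $W=0$ if this norm vanishes. Cauchy–Schwarz gives
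$$A\|O^\flat\|_b+(1-\lambda)\langle\sigma\cdot\tilde O\rangle\le A_\lambda\|O\|_{b+1},\qquad A_\lambda^2=(1+\lambda^2\gamma)A^2+(1-\lambda)^2mF(d-1).\tag{B.9}$$

*Step 4: the smoothness of $O^\flat$.* With $Y=(I+\lambda G)\tilde O$,
$$\nabla_iO^\flat=(\nabla_iP)\,\mathbb E[Y\mid v]+P\,\mathbb E[\sigma_iY\mid v]+P\,\mathbb E[(I+\lambda G)\nabla_i\tilde O\mid v].$$
We bound the three terms in turn.

- For any vector $y$ we have $\sum_i\|(\nabla_iP)y\|^2\le d\|y\|^2$. So the first term has norm at most $C\sqrt d\,\|O\|_{b+1}$.
- The score has covariance $mFP$. By Bessel's inequality, the second term has norm at most $C\sqrt m\,\|O\|_{b+1}$.
- Pair the third term with fields $W$ and use (B.8) without the $\sigma$ term. Its norm is at most $\sqrt{1+\lambda^2\gamma}\,\|\nabla O\|_{b+1}$.

Therefore
$$\|\nabla O^\flat\|_b\le\sqrt{1+\lambda^2\gamma}\,\|\nabla O\|_{b+1}+C\sqrt d\,\|O\|_{b+1}.\tag{B.10}$$

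*Step 5: conclusion.* Apply the admissibility of $A$ to $O^\flat$ in (B.7), and insert (B.9) and (B.10). Since $A\sqrt{1+\lambda^2\gamma}\le A_\lambda$, the number $A_\lambda+C\delta A+C\sqrt{S+d}/\delta$ is admissible at time $b+1$.

Finally, $mF/(d-1)=\tau/(1+\theta)$. Using (ii),
$$\min_{0\le\lambda\le1}\frac{A_\lambda^2}{(d-1)^2}=j+\Big(\frac1{\gamma j}+\frac{1+\theta}\tau\Big)^{-1}\le j^*.\qquad∎$$

## References

- Allen-Zhu, Z. & Li, Y. (2017). First efficient convergence for streaming k-PCA. *FOCS*.
- Arrazola, J. M. & Lütkenhaus, N. (2014). Quantum communication with coherent states and linear optics. *Phys. Rev. A* 90.
- Baik, J., Ben Arous, G. & Péché, S. (2005). Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. *Ann. Probab.* 33.
- Bakry, D., Gentil, I. & Ledoux, M. (2014). *Analysis and Geometry of Markov Diffusion Operators*. Springer.
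- Ben Arous, G., Gheissari, R. & Jagannath, A. (2021). Online stochastic gradient descent on non-convex losses from high-dimensional inference. *JMLR* 22.
- Bennett, C., Bernstein, E., Brassard, G. & Vazirani, U. (1997). Strengths and weaknesses of quantum computing. *SIAM J. Comput.* 26.
- Bhatia, R. (1997). *Matrix Analysis*. Springer.
- Bobkov, S., Chistyakov, G. & Götze, F. (2017). Second-order concentration on the sphere. *Commun. Contemp. Math.* 19.
- Bouland, A., Ding, M. & Jain, S. (2026). Exponential quantum space advantage in random data streams. arXiv:2610.03645.
- Braverman, M., Garg, A., Ma, T., Nguyen, H. & Woodruff, D. (2016). Communication lower bounds for statistical estimation problems via a distributed data processing inequality. *STOC*.
- Dey, A. (2026). The phase transition in online PCA depends on n/d log(d), not n/d. arXiv:2607.23914.
- Dudeja, R. & Hsu, D. (2024). Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. *Ann. Statist.* 52.
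- Fast learning requires good memory, even quantum memory: a tight time-space lower bound for parity learning (2026). arXiv:2612.45339.
- Garg, S., Hastings, J., Pabbaraju, C. & Sharan, V. (2026). A unified approach to memory-sample tradeoffs for detecting planted structures. arXiv:2603.00770.
- Gavinsky, D., Kempe, J., Kerenidis, I., Raz, R. & de Wolf, R. (2007). Exponential separations for one-way quantum communication complexity, with applications to cryptography. *STOC*.
- Gill, R. & Levit, B. (1995). Applications of the van Trees inequality. *Bernoulli* 1.
- Hardt, M. & Price, E. (2014). The noisy power method. *NeurIPS*.
- Jain, P., Jin, C., Kakade, S., Netrapalli, P. & Sidford, A. (2016). Streaming PCA: matching matrix Bernstein and near-optimal finite sample guarantees for Oja's algorithm. *COLT*.
- Jayram, T. S. (2009). Hellinger strikes back. *APPROX-RANDOM*.
- Le Gall, F. (2006). Exponential separation of quantum and classical online space complexity. *SPAA*.
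- Ledoux, M., Nourdin, I. & Peccati, G. (2015). Stein's method, logarithmic Sobolev and transport inequalities. *GAFA* 25.
- Li, C. J., Wang, M., Liu, H. & Zhang, T. (2018). Near-optimal stochastic approximation for online principal component estimation. *Math. Program.* 167.
- Liu, Q., Raz, R. & Zhan, W. (2023). Memory-sample lower bounds for learning with classical-quantum hybrid memory. *STOC*.
- Lloyd, S., Mohseni, M. & Rebentrost, P. (2014). Quantum principal component analysis. *Nature Physics* 10.
- Mitliagkas, I., Caramanis, C. & Jain, P. (2013). Memory limited, streaming PCA. *NeurIPS*.
- Oja, E. (1982). Simplified neuron model as a principal component analyzer. *J. Math. Biol.* 15.
- Paul, D. (2007). Asymptotics of sample eigenstructure for a large dimensional spiked covariance model. *Statist. Sinica* 17.
- Pensia, A., Gupta, D., Verchand, K., Sharan, V. & Vedantam, A. (2026). Memory-sample tradeoffs in high-dimensional statistics. arXiv:2612.42591.
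- Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. *Lecture Notes in Math.* 1206.
- Raz, R. (2018). Fast learning requires good memory. *J. ACM* 66.
- Rudelson, M. & Vershynin, R. (2013). Hanson–Wright inequality and sub-Gaussian concentration. *Electron. Commun. Probab.* 18.
- Shamir, O. (2014). Fundamental limits of online and distributed algorithms for statistical learning and estimation. *NeurIPS*.
- Simchowitz, M., El Alaoui, A. & Recht, B. (2018). Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. *STOC*.
- Vershynin, R. (2010). Introduction to the non-asymptotic analysis of random matrices. arXiv:1011.3027.
- Vu, V. & Lei, J. (2013). Minimax sparse principal subspace estimation in high dimensions. *Ann. Statist.* 41.
- Wang, C. & Lu, Y. M. (2016). Online learning for sparse PCA in high dimensions: exact dynamics and phase transitions. *IEEE ITW*.
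- Watrous, J. (2018). *The Theory of Quantum Information*. Cambridge University Press.
- Zhao, H., Zlokapa, A., Neven, H., Babbush, R., Preskill, J., McClean, J. & Huang, H.-Y. (2026). Exponential quantum advantage in processing massive classical data. arXiv:2604.07639.
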